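\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\bA}{\mathbf A}
\newcommand{\bF}{\mathbf F}
\newcommand{\bT}{\mathbf T}
\newcommand{\sH}{\mathsf H}
\newcommand{\sL}{\mathsf L}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\sw}{\mathsf w}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\tW}{\widetilde W}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}
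\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title{Rotating black holes in $SU(2)$ Einstein--Yang--Mills theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $SU(2)$ Einstein--Yang--Mills equations admit rotating, asymptotically flat black holes with non-abelian hair, as predicted by Sudarsky and Wald and found numerically by Kleihaus and Kunz. Given any rotating subextremal Kerr metric and any integer $n\ge1$, we construct, for all small values of the coupling constant, a stationary axisymmetric solution with the same surface gravity and angular velocity, whose connection is irreducible and has winding number $n$. Equivalently, at fixed coupling, sufficiently large black holes can carry hair at every subextremal rate of rotation. The connection is not small. It is produced by a min-max construction on compact $3$-manifolds exhausting the exterior, and a conservation law shows that no energy is lost at the horizon or at infinity.
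\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $g$ be a Lorentzian metric on a $4$-manifold, and let $\bA$ be a connection on the trivial $SU(2)$-bundle, with curvature $\bF$. We identify $\mathfrak{su}(2)$ with $(\RR^3,\times)$. Given a coupling constant $\alpha\ge0$, the \textbf{Einstein--Yang--Mills equations} are
\begin{equation}\label{EYM}
\Ein_g=\alpha\bT,\qquad d_{\bA}{*_g}\bF=0,
\end{equation}
where $\bT_{\mu\nu}=2\ip{\bF_{\mu\lambda},\bF_\nu{}^\lambda}-|\bF|_g^2\,g_{\mu\nu}$ and $|\bF|^2_g=\frac12\ip{\bF_{\mu\nu},\bF^{\mu\nu}}$.

We fix $0<a<1$ and consider the Kerr metric with horizon at $r=1$,
\[
g_0=-\frac{\Delta}{\Sigma}(dt-a\sin^2\theta\,d\phi)^2+\frac{\sin^2\theta}{\Sigma}\big((r^2+a^2)d\phi-a\,dt\big)^2+\Sigma\Big(\frac{dr^2}{\Delta}+d\theta^2\Big),
\]
where $\Delta=(r-1)(r-a^2)$ and $\Sigma=r^2+a^2\cos^2\theta$. Up to scaling, this is the general rotating subextremal Kerr metric. Its surface gravity and angular velocity are
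\[
\kappa=\frac{1-a^2}{2(1+a^2)},\qquad \Omega=\frac{a}{1+a^2}.
\]
Define $s\in\RR$ by $ds=(r^2+a^2)\Delta^{-1}dr$. In the Kruskal coordinates $x^\pm=e^{\kappa(s\pm t)}$, $\theta$, $\tilde\phi=\phi-\Omega t$, the metric $g_0$ is analytic on the closed wedge $\cW=\{x^\pm\ge0\}\times S^2$, whose boundary is the bifurcate horizon. We call a tensor on $\{r>1\}$ \emph{invariant} if it is preserved by translations in $t$ and $\phi$, by $(t,\phi)\mapsto(-t,-\phi)$, and by $\theta\mapsto\pi-\theta$.

\subsection{Statements}

A connection is \emph{irreducible} if its adjoint bundle has no non-zero parallel section. It is \emph{stationary and axisymmetric} if $\iota_{\pa_t}\bF$ and $\iota_{\pa_\phi}\bF$ are $d_{\bA}$-exact. When both properties hold, there is a unique section $\psi$ with $d_{\bA}\psi=-\iota_{\pa_\phi}\bF$, and we say that $\bA$ has \emph{winding number} $n$ if $|\psi|=n$ on the axis.

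\begin{thm}[Rotating black holes with hair]\label{main}
Let $0<a<1$ and let $n\ge1$ be an integer. There exist $\alpha_0,C>0$ such that for every $\alpha\in[0,\alpha_0]$, equations \eqref{EYM} have a solution $(g,\bA)$ with the following properties.
\begin{enumerate}
\item[(a)] The metric $g$ is invariant. Both $g$ and, in a suitable gauge, $\bA$ are smooth on all of $\cW$. In particular $\pa\cW$ is a bifurcate Killing horizon with surface gravity $\kappa$ and angular velocity $\Omega$.
\item[(b)] We have $g-g_0=O(\alpha)$ in $C^1_{\rm loc}(\{r>1\})$, and in Cartesian components on $\{r\ge2\}$,
\[
|\pa^k(g-g_0)|\le C\alpha\, r^{-3/4-k}\quad(k=0,1,2),\qquad |\bF_{\mu\nu}|\le Cr^{-2}.
\]
\item[(c)] The connection $\bA$ is irreducible, stationary and axisymmetric, with winding number $n$.
\item[(d)] If $\alpha>0$, then $g$ is not isometric to a Kerr--Newman exterior.
\end{enumerate}
\end{thm}

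The case $\alpha=0$ says that every rotating subextremal Kerr exterior carries infinitely many inequivalent irreducible stationary Yang--Mills fields of finite energy. For $\alpha>0$, the pair $(\alpha^{-1}g,\bA)$ solves \eqref{EYM} with coupling constant $1$. Since $\Omega/\kappa=2a/(1-a^2)$ takes every positive value, we obtain the following.

\begin{coro}[Fixed coupling]
Let $\alpha=1$. For every $\lambda>0$, every $n\ge1$ and every sufficiently small $\kappa>0$, there is a stationary, axisymmetric, asymptotically flat black hole solution of \eqref{EYM} with surface gravity $\kappa$ and angular velocity $\lambda\kappa$, whose connection is irreducible with winding number $n$.
\end{coro}

We do not treat small black holes or the extremal limit. Nor do we determine the Yang--Mills charges of the solutions.

The proof follows the scheme by which Cheng, Fadel and Lara \cite{CFL} obtain Yang--Mills--Higgs critical points on $\RR^3$. They apply min-max on a compact $3$-manifold to families pinned at minima, and bound the min-max values on both sides, uniformly in a degenerating parameter. Their lower bound comes from a topological constraint on a region of unit size after rescaling. They then pass to a non-compact limit, and use the conservation law of the stress tensor to rule out loss of energy in necks.

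Two further difficulties arise here. The first is the ergoregion, where the energy density is indefinite. We overcome it by observing that one particular Kerr--Newman potential is spacelike on the whole exterior, for every $a<1$. Dividing by this potential exhibits the energy as a constant plus a sum of squares (Proposition \ref{lower}).

The second is that a min-max solution may be degenerate, so gravity cannot be switched on by the implicit function theorem. Nor can the metric be eliminated beforehand, because the stress tensor of a finite-energy field lies only in $L^1$. We therefore eliminate the metric for regular sources only, and extend the resulting term of the action to a Lipschitz function on $L^1$ (Lemma \ref{extension}). A priori estimates then show that the critical points of the extended functional are true solutions.

\subsection{Context}

Under standard hypotheses, stationary Einstein--Maxwell black holes belong to the Kerr--Newman family; see \cite{CCH}. This picture changed with the numerical discovery of static Einstein--Yang--Mills solitons by Bartnik and McKinnon \cite{BM}, and of static black holes by Volkov and Gal'tsov, Bizo\'n, and K\"unzle and Masood-ul-Alam; see \cite{VG}. Those black holes are spherically symmetric, and their existence was proved by ODE methods by Smoller, Wasserman and Yau \cite{SWY} and by Breitenlohner, Forg\'acs and Maison \cite{BFM}. For spherical Yang--Mills fields on a fixed Schwarzschild background, see H\"afner and Huneau \cite{HH}.

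Sudarsky and Wald \cite{SW} characterized stationary black holes as constrained critical points of the mass. They explained the static solutions by a heuristic mountain pass between gauge-equivalent minima, in the spirit of Taubes \cite{T} and Manton \cite{M}, and predicted rotating ones. Volkov and Straumann \cite{VS} found rotating solutions to first order in the angular momentum. Kleihaus and Kunz \cite{KK} then computed them numerically; see also \cite{KKN}. Our functional and our paths implement the idea of \cite{SW}, and our symmetry class is the axial ansatz of the numerical papers. We know of no earlier existence proof, even for slow rotation or for $\alpha=0$.

The closest rigorous results concern small matter fields. Chodosh and Shlapentokh-Rothman \cite{CS} constructed rotating black holes with massive scalar hair by bifurcation from Kerr. Chru\'sciel, Delay and Klinger \cite{CDK} constructed stationary black holes with small Yang--Mills fields when the cosmological constant is negative, using free data at conformal infinity.

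\subsection{Notation and conventions}

The slice $\{t=0\}$ is $X=\RR_s\times S^2$, and $X_j=[-j,j]\times S^2$. Norms, integrals, $\dv$ and $\curl$ on $X$ refer to the product metric. The integral of a $t$-independent spacetime density means its integral over $X$ per unit of $t$. A prime on a function of $s$ denotes $d/ds$. We put
\[
P=\Delta/(r^2+a^2)^2,\qquad p=P'/P.
\]
Thus $p\to2\kappa$ as $s\to-\infty$, while $P\sim r^{-2}$ and $p\sim-2/r$ as $s\to+\infty$.

Unless otherwise indicated, constants depend only on $a$ and $n$. Three parameters are chosen in this order: a small $\ep$, a large $K$ (fixed in Proposition \ref{horizon}), and a small $\alpha_0$. The labels (U1), (U2), (Cl), (W) and (V) refer to the standard results stated in Appendix \ref{app}.

\subsection{Organization}

Section \ref{s2} sets up the variational problem, and Section \ref{s3} eliminates the metric. Section \ref{s4} contains the min-max construction on $X_j$. Section \ref{s5} gives estimates that are uniform in $j$, and Section \ref{s6} proves Theorem \ref{main}.

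\section{The variational setting}\label{s2}

In \S\ref{s21} we introduce function spaces for metrics. In \S\ref{s22} we write the stationary Yang--Mills equations in Hamiltonian form. In \S\ref{s23} we describe the symmetry class and its two abelian solutions.

\subsection{Invariant tensors}\label{s21}

Following Gibbons and Hawking \cite{GH}, substitute $t=-i\tau$ in the coordinates $(t,s,\theta,\tilde\phi)$. Put $w=e^{\kappa(s+i\tau)}$ and $M=\mathbb C_w\times S^2$, and call $\{w=0\}$ the \emph{bolt}. An invariant tensor becomes a complex tensor on $M$ minus the bolt, preserved by rotations of $w$ and $\tilde\phi$. Since the coefficients do not depend on $t$ or $\tilde\phi$, the substitution is a constant change of frame, and it commutes with all natural differential operators.

The Kerr metric becomes a smooth complex metric on $M$. Conversely, an invariant tensor which is smooth on $M$ is smooth on $\cW$. Indeed, by Whitney's theorem on even functions its coefficients are monomials in $w,\bar w$ times smooth functions on $\{|w|^2\ge0\}\times S^2$, and we replace $(w,\bar w)$ by $(x^-,x^+)$.

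Let $W^{k,5}_{-\delta}$ be the space of invariant tensors which are of class $W^{k,5}$ on $\{r\le4\}\subset M$ and whose Cartesian components satisfy
\[
\sum_{l\le k}\int_{\{r\ge2\}\subset\RR^3}|r^{\delta+l}\pa^lh|^5\,r^{-3}dx<\infty.
\]
We write $L^5_{-\delta}=W^{0,5}_{-\delta}$. Elements of $W^{2,5}_{-\delta}$ are $C^1$, with $|h|+r|\pa h|\le C\|h\|r^{-\delta}$.

\subsection{The Hamiltonian}\label{s22}

The vector $\pa_t+c\,\pa_\phi$ is timelike for $c=a/(r^2+a^2)$. It is also timelike for $c=\Omega$ when $r-1>0$ is small, and for $c=0$ when $r\ge2$. By convexity we can fix a function $\varpi(s)$, equal to $\Omega$ for $s\le-s_0$ and to $0$ for $s\ge s_0$, with $s_0\ge1$, such that
\[
Z=\pa_t+\varpi\,\pa_\phi\quad\text{is timelike on }\{r>1\}.
\]
A $2$-form $\bF$ is determined by its pullback $F$ to $X$ together with $E=-\iota_Z\bF|_X$. Put $B=*F$. For an invariant metric $g$ near $g_0$, let $\sL_g(B,E)$ be the density of $|\bF|_g^2\vol_g$ on $X$. This quadratic form is negative definite in $E$ because $X$ is spacelike. It is positive definite on $\{E=0\}$ because $Z$ is timelike. Hence
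\begin{equation}\label{legendre}
\sH_g(\Phi,\Phi)=\max_E\big(\sL_g(B,E)+2\ip{D,E}\big),\qquad\Phi=(B,D),
\end{equation}
is positive definite. Split $\Phi$ into its $s$-component $\Phi^n$ and its tangential part $\Phi^t$, and write
\[
u=(\Phi^t,\sqrt P\,\Phi^n),\qquad \sH_g(\Phi,\Phi)=G_g(u,u).
\]
By conformal invariance, the $6\times6$ matrix $G_g$ is a smooth function of the components of $g/\Sigma$ in the frame consisting of $Z/\sqrt P$, $\pa_s/\sqrt P$ and unit vectors of $S^2$.

Reading off these components for $g_0$, we find that $G_0=G_{g_0}$ is uniformly positive definite and bounded in $C^1$, and that
\begin{equation}\label{ends}
|G_0-G_-|+|\pa_sG_0|\le C\sqrt P\ \ (s\le0),\qquad |G_0-G_+|+r|\pa_sG_0|\le C/r\ \ (s\ge0).
\end{equation}
Here $G_+$ is the identity, and $G_-$ is the matrix of the static metric
\[
\hat g=P(-dt^2+ds^2)+d\theta^2+\frac{(1+a^2)^2\sin^2\theta}{(1+a^2\cos^2\theta)^2}\,d\tilde\phi^2 .
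\]
Neither $G_+$ nor $G_-$ couples $\Phi^n$ to $\Phi^t$. On $M$, the metric $\hat g$ is smooth and Riemannian.

For any positive form $\sH(\Phi,\Phi)=G(u,u)$, define $(H,E)$ by $\sH(\Phi,\Phi')=\ip{H,B'}+\ip{E,D'}$. We study the following system for a connection $A$ on $X$ with curvature $F$, a vector density $D$, and sections $\chi,\psi$:
\begin{equation}\label{sys}
\begin{gathered}
E=d_A\chi-\psi\,d\varpi,\qquad \dv_AD=0,\qquad \curl_AH=[\chi,D]-\varpi'D^n\pa_\phi,\\
d_A\psi=-\iota_{\pa_\phi}F,\qquad \nabla^A_\phi\chi=[\psi,\chi].
\end{gathered}
\end{equation}
On $X_j$ we add the boundary conditions $\chi=0$ and $H^t=0$. In weak form, the latter means that the third equation is tested against arbitrary $1$-forms.

The first line of \eqref{sys} consists of the Euler--Lagrange equations of
\[
\int\sH(\Phi,\Phi)-2\ip{D,d_A\chi-\psi\,d\varpi},
\]
where a variation $b$ of $A$ changes $\psi$ by $b(\pa_\phi)$. The second line says that all fields are independent of $\phi$ in any local gauge with $A(\pa_\phi)=\psi$. Such gauges exist off the axis. The connection
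\begin{equation}\label{bA}
\bA=A+(\chi-\varpi\psi)\,dt
\end{equation}
has $-\iota_Z\bF|_X=d_A\chi-\psi\,d\varpi$. Therefore, when $G=G_g$, eliminating $D$ gives the Yang--Mills action of $g$ on fields independent of $t$ and $\phi$. So \eqref{sys} then says that $\bA$ is a stationary axisymmetric Yang--Mills connection for $g$.

We set
\[
\cH(A,D)=\int_X G_0(u,u)+2\varpi'\ip{D^n,\psi},
\]
and write $\cH_j$ for the same integral over $X_j$, where $j>s_0$.

\subsection{Symmetric configurations}\label{s23}

Let $\Gamma$ be the group generated by the rotations $\phi\mapsto\phi+c$ and the reflections $\phi\mapsto-\phi$ and $\theta\mapsto\pi-\theta$. Let $R\colon\Gamma\to SO(3)$ send these, respectively, to the rotation by $nc$ about $e_3$, the half-turn about $e_2$ and the half-turn about $e_3$. A pair $(A,D)$ is \emph{symmetric} if $\gamma^*A=R(\gamma)A$ and $\gamma^*D=\pm R(\gamma)D$, with the minus sign exactly when $\gamma$ reverses $\pa_\phi$. We let $\Gamma$ act on $6\times6$ matrices with the same sign rule. Then $G_g$ is $\Gamma$-invariant.

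Put $\hat e_1=(\cos n\phi,\sin n\phi,0)$ and $\hat e_2=e_3\times\hat e_1$. A symmetric connection has the form
\[
A=\nu\,\hat e_2+(\psi-ne_3)\,d\phi,\qquad\nu=\nu_s\,ds+\nu_\theta\,d\theta,\qquad\psi\perp\hat e_2 .
\]
This defines $\psi$. In the frame $(\hat e_1,\hat e_2,e_3)$ the connection form is $\nu\hat e_2+\psi\,d\phi$, with coefficients independent of $\phi$. If $A$ is smooth, then $\psi=ne_3$ and $\nu_s=0$ on the axis. Integrating $|\nabla^A_\theta\psi|=|B^n|\sin\theta$ from the nearer pole gives
\begin{equation}\label{poincare}
\big||\psi|-n\big|\le C\sin\theta\,\|B^n(s,\cdot)\|_{L^2(S^2)},\qquad\text{and hence}\qquad\int P|\psi|^2\le C(1+\|u\|_2^2).
\end{equation}
By density this also holds for $A\in W^{1,2}$.

The electric and magnetic Kerr--Newman potentials
\[
\bA_e=n\,d\phi-\frac{nar}{\Sigma}(dt-a\sin^2\theta\,d\phi),\qquad
\bA_m=\frac{n\cos\theta}{\Sigma}\big((r^2+a^2)d\phi-a\,dt\big)
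\]
solve Maxwell's equations for $g_0$. For $*\in\{e,m\}$ they give real-valued solutions of \eqref{sys} with $G=G_0$, $\psi_*=\bA_*(\pa_\phi)$ and $\chi_*=\bA_*(Z)$. We have $\psi_e\ge n$, with equality on the axis, while $\psi_m=\pm n$ on the two halves of the axis. Moreover $|\chi_*|\le CrP$ and $|u_*|\le C\sqrt P$, and $D_*$ has no $\phi$-component.

Since $\chi_*\to0$ at both ends, the value $L_*$ of $\cH$ on these solutions is $\int|\bF_*|^2_{g_0}\vol_{g_0}$. From $|\bF_m|^2_{g_0}=n^2\operatorname{Re}(r+ia\cos\theta)^{-4}=-a^{-2}|\bF_e|^2_{g_0}$ we get
\[
L_e=-\frac{4\pi n^2a^2}{1+a^2},\qquad L_m=\frac{4\pi n^2}{1+a^2}.
\]
Finally, $\Sigma\bA_e=n\big((r^2+a^2)d\phi-a\,dt\big)+na(1-r)(dt-a\sin^2\theta\,d\phi)$. This yields the inequality on which our lower bound rests:
\begin{equation}\label{spacelike}
|\bA_e|^2_{g_0}=\frac{n^2}{\Sigma}\Big(\frac1{\sin^2\theta}-\frac{a^2(r-1)}{r-a^2}\Big)\ge\frac{(1-a^2)n^2}{\Sigma\sin^2\theta}.
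\end{equation}

\section{The gravitational term}\label{s3}

In \S\ref{s31} we show that the gauge-fixed linearized Einstein operator of Kerr is invertible on invariant tensors. In \S\ref{s32} we use this to replace the metric by a Lipschitz function of the source.

Let $\delta=-\dv_{g_0}$, let $\delta^*$ be its adjoint, and let $\beta h=\delta h+\frac12d\tr h$. Let $\Delta_L$ be the Lichnerowicz operator of $g_0$. Since $g_0$ is Ricci-flat,
\begin{equation}\label{ids}
\Ric'(h)=\tfrac12\Delta_Lh-\delta^*\beta h,\qquad\beta\Delta_L=\nabla^*\nabla\beta,\qquad2\beta\delta^*=2\delta\beta^*=\nabla^*\nabla=d\delta+\delta d .
\end{equation}

\subsection{Non-degeneracy of the Kerr metric}\label{s31}

\begin{lemm}\label{oneforms}
Let $\xi$ be an invariant $1$-form, smooth on $M$, with $\nabla^*\nabla\xi=0$ and $\xi=O(r^{1/4})$. Then $\xi=0$.
\end{lemm}

\begin{proof}
An invariant harmonic function $f$ satisfies $\pa_r(\Delta\,\pa_rf)+\Delta_{S^2}f=0$. If it is regular at the bolt, its component of degree $l$ on $S^2$ is a Legendre polynomial of degree $l$ in an affine function of $r$. Odd $l$ are excluded by the equatorial reflection. So $f$ is constant whenever $f=o(r^2)$.

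The function $\delta\xi$ is harmonic, and it is $O(r^{-3/4})$ by interior estimates, so it vanishes. By invariance $\xi$ is a combination of $dr$ and $d\theta$. Write $d\xi$ as $f_1$ times the area form of the $(r,\theta)$-surfaces. Then $\delta d\xi=0$ says that $f_1\sqrt\Delta\sin\theta$ is constant, and regularity on the axis gives $f_1=0$. Thus $\xi=df$ with $f$ invariant, harmonic and $O(r^{5/4})$. Hence $\xi=0$.
\end{proof}

\begin{prop}\label{nondeg}
The operators $\nabla^*\nabla$ on $1$-forms and $\Delta_L$ on symmetric $2$-tensors are isomorphisms from $W^{2,5}_{-3/4}$ to $L^5_{-11/4}$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to injectivity.} On invariant tensors we may subtract from either operator a large multiple of $\mathcal L_{\pa_\tau}^2+\mathcal L_{\pa_{\tilde\phi}}^2$. The form $g_0^{-1}$ is positive on real covectors annihilating $\pa_\tau$ and $\pa_{\tilde\phi}$, so the result is strongly elliptic on $\{r\le4\}\subset M$. On $\{r\ge2\}\subset\RR^3$ both operators are elliptic and asymptotic to the flat Laplacian. By (W) they are Fredholm. They are formally self-adjoint, and the dual of $L^5_{-11/4}$ is $L^{5/4}_{-1/4}$. So (W) also identifies each cokernel with the kernel.

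Lemma \ref{oneforms} now settles the case of $1$-forms. Suppose $\Delta_Lh=0$. By \eqref{ids} and Lemma \ref{oneforms} we have $\beta h=0$ and $\Ric'(h)=0$. We follow Carter's argument \cite{Ca}, in the harmonic map form of \cite{We}, using the notation of (V). A subscript $h$ denotes the variation induced by $h$.

\emph{Step 2: Weyl gauge.} Write $r=m+\ell\cosh\sigma$, where $m$ is the mass and $\ell=\sqrt{m^2-a^2}$. Then $q=\Sigma(d\sigma^2+d\theta^2)$ and
\[
\zeta:=z+i\varrho=\ell\cosh(\sigma+i\theta).
\]
We work on the cylinder $\RR_\sigma\times(\RR/2\pi\mathbb Z)_\theta$, which is the fixed surface in $M$ of $(\tau,\tilde\phi)\mapsto(-\tau,-\tilde\phi)$. There $\varrho_h=\frac12\varrho(\tr h-\tr_qh)$ is smooth. The variation of $*_qd\varrho$ is closed, and it is exact because it is even in $\theta$. So $z_h$ is well defined, and we normalize it to be odd under $\theta\mapsto\pi-\theta$. We have $\zeta_h=O(r^{1/4})$.

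Let $\ell_h$ be the value of $z_h$ at the pole $(\sigma,\theta)=(0,0)$, and define a vector field $\xi$ by
\[
d\zeta(\xi)=\zeta_h-(\ell_h/\ell)\,\zeta .
\]
The right side vanishes at the two poles, which are the zeros of $\zeta'$, both simple. The linearized Cauchy--Riemann equation has the form $\bar\pa\zeta_h=f\zeta'$ with $f$ smooth. So locally the right side is a smooth multiple of $\zeta'$ plus a holomorphic function, and $\xi$ is smooth. By its parities it extends to a smooth invariant vector field on $M$. Moreover $\xi=O(r)$, and $\xi=O(r^{1/4})$ if $\ell_h=0$.

The quantities $\ell$ and $J=ma$ are coordinates on the Kerr family, and $J$ is proportional to the jump of $\sy$ between the two halves of the axis. We can therefore choose a variation $\dot g$ within this family, in the coordinates $(t,\sigma,\theta,\phi)$, such that
\[
k=h-\mathcal L_\xi g_0-\dot g\quad\text{satisfies}\quad\zeta_k=0,\quad\text{and}\quad\sy_k=0\text{ on the axis}.
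\]

\emph{Step 3: conclusion.} The pair $(\sx_k,\sy_k)$ is a Jacobi field along a harmonic map to the hyperbolic plane. Hence $(\sx_k^2+\sy_k^2)/\sx^2$ is subharmonic on $\RR^3\setminus\{\varrho=0\}$. We check that it is bounded and tends to zero at infinity.

The ratio $\sx_k/\sx$ is bounded where $r$ is bounded. It equals the variation of $\log(\sx/\varrho^2)$, to which $h$ contributes $O(r^{-3/4})$ at infinity and the other two terms contribute $O(r^{-1})$. The formula for the twist form gives $|d\sy_h|_q\le Cr^{1/4}\sin\theta$. The other two terms contribute $O(\sin^2\theta)$ to $\sy_k$, apart from their values on the axis. Integrating from the axis gives $|\sy_k|\le Cr^{5/4}\sin^2\theta$, while $\sx\ge r^2\sin^2\theta$. Since a line has zero capacity in $\RR^3$, the maximum principle gives $\sx_k=\sy_k=0$.

By (V), $\sw_k$ and $\lambda_k$ are constant. The first vanishes by decay at infinity, and the second by regularity on the axis. Thus $h=\mathcal L_\xi g_0+\dot g$, and so $\dot g$ is smooth on $M$. This forces $\dot\Omega=0$, because $\Omega$ is the value of $\sw$ at the bolt. It also forces $\dot\kappa=0$, because $\kappa$ determines the cone angle there.

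On the Kerr family, $\kappa^2+\Omega^2=1/(4r_+^2)$ and $\Omega/\kappa=2x/(1-x^2)$ with $x=a/r_+$. So $\dot g=0$ and $\ell_h=0$. Finally $\nabla^*\nabla\xi=\beta h=0$, and Lemma \ref{oneforms} gives $\xi=0$.
\end{proof}

\subsection{Elimination of the metric}\label{s32}

Let $\mu$ be $r^4P$ times the product measure on $X$, which is comparable to $\vol_{g_0}$. Let $L^1$ denote the $\Gamma$-invariant, $\mu$-integrable fields of symmetric $6\times6$ matrices, and write $(N,S)=\int\tr(NS)\,d\mu$. The \emph{source} of $\Phi$ is the Gram matrix
\[
S(\Phi)=(r^4P)^{-1}\ip{u\otimes u},\qquad\text{so that}\qquad(N,S(\Phi))=\int N(u,u).
\]
Let $\cN$ be the set of $\Gamma$-invariant symmetric matrix fields satisfying
\begin{equation}\label{cN}
|N|+r|\pa_sN|+r\sqrt P\,|\nabla_{S^2}N|\le\ep r^{-3/4}.
\end{equation}
It is convex and symmetric. It is compact for locally uniform convergence, and hence weak-$*$ compact in $L^\infty$. The formula $\|S\|_{\cN}=\max_{N\in\cN}(N,S)$ defines a norm on $L^1$, with $\|S\|_{\cN}\le\ep\|S\|_{L^1}$. Let $\cK\subset L^1$ be the closed ball of radius $K$ in $L^5_{-7/2}$.

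\begin{prop}\label{W}
Given $\ep$ and $K$, there is $\alpha_0>0$ such that the following hold for $\alpha\in[0,\alpha_0]$. For each $S\in\cK$ there is a metric $g=g(S)=g_0+h$, with $\|h\|_{W^{2,5}_{-3/4}}\le CK\alpha$, such that
\begin{equation}\label{gf}
\int\ip{\Ein_g,k}_g\vol_g+\int\ip{\beta h,\beta k}_{g_0}\vol_{g_0}+2\alpha\,(G_g'k,S)=0\quad\text{for all }k\in W^{2,5}_{-3/4}.
\end{equation}
Moreover, there is a $C^1$ function $W$ on $\cK$ with $W(0)=0$ and $W'(S)=G_{g(S)}-G_0\in\frac12\cN$. If $S_i\rightharpoonup S$ weakly in $\cK$, then $W'(S_i)\to W'(S)$ locally uniformly.
\end{prop}

\begin{proof}
The left side of \eqref{gf} is the $g_0$-pairing of $k$ with an element of $L^5_{-11/4}$ which depends smoothly on $(h,\alpha S)$. By \eqref{ids}, its derivative in $h$ at the origin is the trace reversal of $\frac12\Delta_L$. Proposition \ref{nondeg} and the implicit function theorem give a solution $h$, unique in a small ball. For small $\alpha_0$ we have $G_g-G_0\in\frac12\cN$.

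The first two terms of \eqref{gf} are the derivative of
\[
I(h)=-\int\big(R_g\vol_g-R'(h)\vol_{g_0}\big)+\frac12\int\ip{\beta h,\beta h}_{g_0}\vol_{g_0},
\]
where $R'(h)$, the linearized scalar curvature, is a divergence. The integrand is at least quadratic in $h$, so $I$ is smooth near $0\in W^{2,5}_{-3/4}$. Put $W(S)=I(h)/2\alpha+(G_g-G_0,S)$, or $W=0$ if $\alpha=0$. The formula for $W'$ follows from \eqref{gf}.

If $S_i\rightharpoonup S$, a subsequence of the corresponding $h_i$ converges weakly in $W^{2,5}_{-3/4}$ and strongly in $C^1_{\rm loc}$. The limit solves \eqref{gf}, so it equals $h$ by uniqueness.
\end{proof}

We extend $W$ to $L^1$ by McShane's formula \cite{Mc}:
\[
\tW(T)=\inf_{S\in\cK}\big(W(S)+\|T-S\|_{\cN}\big).
\]
Below, $\pa\tW$ is the generalized gradient described in (Cl).

\begin{lemm}\label{extension}
For all $T\in L^1$ we have $|\tW(T)|\le\ep\|T\|_{L^1}$ and $\pa\tW(T)\subset\cN$. If $T\in\frac12\cK$, then $\pa\tW(T)=\{W'(T)\}$.
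\end{lemm}

\begin{proof}
Since $\cK$ is convex, $W$ is $\frac12$-Lipschitz for $\|\cdot\|_{\cN}$. So $\tW=W$ on $\cK$, and $\tW$ is $1$-Lipschitz for $\|\cdot\|_{\cN}$. Together with the Hahn--Banach theorem, this gives the first two claims.

Let $T,V\in\frac12\cK$, let $T_i\to T$ in $L^1$, and let $t_i\downarrow0$. Choose $S_i\in\cK$ attaining $\tW(T_i)$ up to an error $t_i^2$. Then
\[
W(T)+\|T_i-T\|_{\cN}\ge\tW(T_i)\ge W(T)+\tfrac12\|T-S_i\|_{\cN}-\|T_i-T\|_{\cN}-t_i^2 .
\]
Hence $\|T-S_i\|_{\cN}\to0$, and so $S_i\rightharpoonup T$ weakly in $\cK$. Use $S_i+t_i(T+V-S_i)\in\cK$ as a competitor for $T_i+t_iV$. By the mean value theorem there are $S_i^*\rightharpoonup T$ with
\[
\frac{\tW(T_i+t_iV)-\tW(T_i)}{t_i}\le\big(W'(S_i^*),V\big)+\tfrac32\|T-S_i\|_{\cN}+t_i\longrightarrow\big(W'(T),V\big).
\]
Thus $(N-W'(T),V)\le0$ for all $N\in\pa\tW(T)$ and all $V\in\frac12\cK$. This gives $N=W'(T)$.
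\end{proof}

\section{Existence of critical points}\label{s4}

In this section we solve \eqref{sys} on $X_j$ at a level strictly between $L_e$ and $L_m$. The lower and upper bounds are proved in \S\ref{s41} and \S\ref{s42}, and the min-max argument is in \S\ref{s43}.

Let $\cC_j$ be the Hilbert space of symmetric pairs $(A,D)\in W^{1,2}\times L^2$ on $X_j$. We impose Gauss' law through the penalty
\[
\Pi_k(A,D)=\max_{\chi\in W^{1,2}_0(X_j)}\int-2\ip{D,d_A\chi}-k^{-1}|d_A\chi|^2 .
\]
The maximizer is unique and depends smoothly on $(A,D)$. It satisfies
\begin{equation}\label{penalty}
\dv_A(D+k^{-1}d_A\chi)=0,\qquad\Pi_k=k^{-1}\|d_A\chi\|_2^2 .
\end{equation}
Extending $S(\Phi)$ by zero, we define on $\cC_j$ the locally Lipschitz functional
\[
\cE=\cH_j+\Pi_k+\tW(S(\Phi)),\qquad\text{where }|\tW(S(\Phi))|\le\ep\|u\|_2^2 .
\]
We also use the linear functional $\Theta(A)=\int_0^1\int_0^\pi\nu_\theta\,d\theta\,ds$, which is continuous by the trace theorem.

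\subsection{The lower bound}\label{s41}

\begin{prop}\label{lower}
There are $c_0,\Lambda>0$ such that the following holds if $\ep$ is small and $j,k$ are large depending on $\ep$. If $\cE(A,D)<L_m+1$, then $\|u\|_2^2\le\Lambda$. If in addition $\Theta(A)=-\pi$, then $\cE(A,D)\ge L_e+c_0-C\ep$.
\end{prop}

\begin{proof}
By density we may assume that $A$ is smooth. Put $U=\psi/\psi_e$. We regard $U$ as a complex function of $(s,\theta)$, equal to $1$ on the axis, with covariant derivative $\nabla=d+i\nu$. Define
\[
\cG=\int_{-s_0}^{s_0}\int_0^\pi\Big(\frac{|\nabla U|^2}{\sin\theta}+|d\nu|^2\sin\theta\Big)d\theta\,ds .
\]

\emph{Step 1.} We claim that
\begin{equation}\label{ground}
\cH_j+\Pi_k\ge L_e+c\,\cG-C\ep(1+\|u\|_2^2).
\end{equation}
Since $\int ds/r$ diverges at both ends, there is a compactly supported cutoff $0\le\eta(s)\le1$ with $\eta=1$ on $[-s_0,s_0]$, $|\eta'|\le\ep/r$, and $\int\eta|\bF_e|^2_{g_0}\vol_{g_0}\ge L_e-\ep$. We take $j$ so large that $\operatorname{supp}\eta\subset(-j,j)$.

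Put $\chi=\chi_eU$ and $E=d_A\chi-\psi\,d\varpi$. By \eqref{legendre}, $G_0(u,u)\ge\eta\,\sL_{g_0}(B,E)+2\eta\ip{D,E}$. Using $\eta\chi$ as a competitor in $\Pi_k$, we obtain
\[
\cH_j+\Pi_k\ge\int\eta\,\sL_{g_0}(B,E)-2\int\eta'\ip{D^n,\chi}-k^{-1}\|d_A(\eta\chi)\|_2^2 .
\]
We have $|\eta'\chi_e|\le C\ep P$. So by \eqref{poincare}, the last two terms are at most $C\ep(1+\|u\|_2^2)$ in absolute value once $k$ is large.

With this $\chi$, the connection \eqref{bA} is $\nu\hat e_2+U\bA_e$ in the rotating frame. Its curvature is $d\nu\,\hat e_2+\nabla U\wedge\bA_e+U\bF_e$. Hence, with all products taken in $g_0$,
\[
|\bF|^2=|\bF_e|^2+\big\langle d\big((|U|^2-1)\bA_e\big),\bF_e\big\rangle+|\nabla U|^2|\bA_e|^2+|d\nu|^2 .
\]
By \eqref{spacelike}, the last two terms are non-negative and contribute at least $c\,\cG$. The form $(|U|^2-1)\bA_e$ is regular on the axis, and $\bF_e$ is co-closed. So after integrating by parts, the second term contributes
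\[
-\int_X\eta'\,(|U|^2-1)\,\Delta\ip{\bA_e,\pa_r\bA_e}_{g_0}.
\]
Here $\Delta\ip{\bA_e,\pa_r\bA_e}_{g_0}=-n^2a^2(r-1)\pa_r(r/\Sigma)=O(rP)$. Another use of \eqref{poincare} proves \eqref{ground}.

\emph{Step 2.} Integrating from the axis gives $\int_{X_{s_0}}|\psi|^2\le C(1+\cG)$. By the definition of $\cH_j$, it follows that $\|u\|_2^2\le C(\cH_j+C+C\cG)$. We bound $\cG$ by \eqref{ground} and use $\cH_j\le\cH_j+\Pi_k\le\cE+\ep\|u\|_2^2$. For small $\ep$ this gives $\|u\|_2^2\le\Lambda$.

\emph{Step 3.} It remains to bound $\cG$ from below when $\Theta(A)=-\pi$. Put
\[
\Theta(s)=\int_0^\pi\nu_\theta\,d\theta,\qquad e(s)=\int_0^\pi\frac{|\nabla_\theta U|^2}{\sin\theta}\,d\theta,\qquad V=\frac{U}{\max(1,|U|)},\qquad J=\ip{iV,\nabla V}.
\]
We use the vorticity identity of Ginzburg--Landau theory:
\[
d(\nu-J)=(1-|V|^2)\,d\nu-2\ip{i\nabla_sV,\nabla_\theta V}\,ds\wedge d\theta .
\]
Since $1-|V|^2\le C\sqrt{e(s)}\sin\theta$, the right side has $L^1$-norm at most $C\cG$ on $[0,1]\times[0,\pi]$. Also $\nu_s-J_s=0$ on the axis, and $\int|J_\theta|\,d\theta\le\sqrt{2e(s)}$. Stokes' theorem and the condition $\Theta(A)=-\pi$ give
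\[
|\Theta(s)+\pi|\le C\big(\cG+\sqrt{\cG}+\sqrt{e(s)}\big),\qquad0\le s\le1 .
\]
On the other hand, parallel transport of $U$ from pole to pole gives $|1-e^{i\Theta(s)}|\le\sqrt{2e(s)}$. At a point where $e(s)\le\cG$, these two inequalities are incompatible if $\cG$ is small.
\end{proof}

\subsection{The upper bound}\label{s42}

\begin{prop}\label{upper}
There is a path $(A_y,D_y)$, $y\in[0,\pi]$, of symmetric pairs on $X$, continuous in each $\cC_j$ and with $\|u_y\|_2$ bounded, such that
\[
\dv_{A_y}D_y=0,\qquad\Theta(A_y)=-2y,\qquad\sup_y\cH(A_y,D_y)<L_m ,
\]
and such that $\cH\le L_e+c_0/2$ at both endpoints.
\end{prop}

\begin{proof}
Let $\vartheta(\theta)$ be smooth, odd under $\theta\mapsto\pi-\theta$, and equal to $1$ near $\theta=0$. Put
\[
v_1=\cos(y\vartheta)e_3-\sin(y\vartheta)\hat e_1,\qquad v_2=\sin(y\vartheta)e_3+\cos(y\vartheta)\hat e_1 .
\]
Define a first path $(A_y^0,D_y^0)$ by
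\[
\nu=y\,d\vartheta,\qquad\psi=\cos y\,\psi_ev_1+\sin y\,\psi_mv_2,\qquad D=\cos y\,D_ev_1+\sin y\,D_mv_2 .
\]
Then $\psi-ne_3=O(\sin^2\theta)$ at both poles, and $A^0_y$ is Lipschitz. The sections $v_1,v_2$ are orthonormal and parallel in $s$ and $\theta$. So Gauss' law holds, and
\[
\cH(A_y^0,D_y^0)=L_e\cos^2y+L_m\sin^2y .
\]

We lower the maximum by using the instability of the Dirac monopole at large distances. As $r\to\infty$, $A_y^0$ tends to a connection $A_y^\infty$ on $S^2$, whose Yang--Mills energy is $Y(A_y^\infty)=4\pi n^2\sin^2y$. With $v_1$ taken at $y=\pi/2$, let
\[
b=\sin^{n-1}\theta\,d\theta\,\hat e_2+\sin^n\theta\,v_1\,d\phi .
\]
This is a smooth symmetric form on $S^2$. For the connection $A^\infty_{\pi/2}+cb$ one finds $\nabla_\theta\psi=(c^2\sin^{2n-1}\theta-n\sin\theta)v_2$. Therefore
\[
Y(A^\infty_{\pi/2}+cb)=4\pi n^2-nc^2\|b\|_2^2+O(c^4).
\]
Since $n$ exceeds the Hardy constant $\frac14$, there is a small $f\in C_c^\infty(1,\infty)$ for which the continuous function
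\[
\Xi(y)=\int_1^\infty\Big(f'(x)^2\|b\|_2^2+x^{-2}\,Y\big(A_y^\infty+f(x)b\big)\Big)dx-4\pi n^2\sin^2y
\]
is negative at $y=\pi/2$.

For large $R$, put $A_y=A_y^0+f(r/R)b$. Let $D_y=D_y^0$ on $\{r\le R\}$. On $\{r>R\}$ let $D_y^t=0$, and let $D_y^n$ be independent of $s$ and equal to its value at $r=R$. Gauss' law persists because $A_y$ has no $ds$-component.

Now $D_e^n=O(1)$, $D_m^n=O(1/r)$ and $\pa_sA_y^0=O(r^{-2})$. Together with \eqref{ends}, this gives, uniformly in $y$ as $R\to\infty$,
\[
\cH(A_y,D_y)\le L_m-(L_m-L_e)\cos^2y+R^{-1}\big(\Xi(y)+C\cos^2y+o(1)\big).
\]
A sufficiently large $R$ has the required properties.
\end{proof}

\subsection{Min-max construction}\label{s43}

\begin{prop}\label{minmax}
There is $c_1>0$ such that the following holds for small $\ep$ and large $j$. There is a weak solution of \eqref{sys} on $X_j$, with $G=G_0+N$ for some $N\in\pa\tW(S(\Phi))$, which satisfies \eqref{poincare} and
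\begin{equation}\label{window}
\|u\|_2^2\le\Lambda,\qquad L_e+c_1\le\cH_j\le L_m-c_1 .
\end{equation}
\end{prop}

\begin{proof}
Let $\omega_k$ be the infimum of $\max\cE$ over all paths in $\cC_j$ joining the endpoints of the path in Proposition \ref{upper}. Every such path meets $\{\Theta=-\pi\}$. By Propositions \ref{lower} and \ref{upper}, there is $c_1>0$ such that $L_e+2c_1\le\omega_k\le L_m-2c_1$ and $\cE\le\omega_k-c_1$ at the endpoints.

\emph{Step 1: almost critical points.} As in \cite[\S2]{CFL}, we measure tangent vectors at $x=(A,D)$ in the gauge-covariant norm
\[
\|(b,D')\|_A^2=\|b\|_2^2+\|\nabla^Ab\|_2^2+\|D'\|_2^2 .
\]
Let $\cD(x)$ be the set of differentials at $x$ of the smooth functionals $\cH_j+\Pi_k+\int N(u,u)$, with $N\in\pa\tW(S(\Phi))$. By (Cl) and the compactness of $\cN$, this set is convex, compact and upper semicontinuous in $x$, and it contains $\pa\cE(x)$. We claim that there is $x_k$ with $|\cE(x_k)-\omega_k|\le1/k$ such that some element of $\cD(x_k)$ has dual norm at most $1/k$.

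If not, we use the deformation argument of Chang \cite{Ch}. At each $x$ with $|\cE(x)-\omega_k|\le1/k$, the Hahn--Banach theorem gives a vector $v$ with $\|v\|_A<1$ on which every element of $\cD(x)$ exceeds $1/(2k)$. Both conditions persist near $x$. A partition of unity and a cutoff in $\cE$ yield a locally Lipschitz vector field. Its flow is complete, because Kato's inequality gives $\|b\|_6\le C_j\|v\|_A$ and $\|b\|_{W^{1,2}}\le C_j(1+\|A\|_3)\|v\|_A$. The backward flow fixes the endpoints and pushes an almost optimal path below $\omega_k$, a contradiction.

\emph{Step 2: compactness.} Write $x_k=(A_k,D_k)$, with associated $N_k,\psi_k,\chi_k$. By averaging over $\Gamma$, the differential is also small on non-symmetric variations. Thus
\begin{multline}\label{PS}
\int\ip{H_k,\curl_{A_k}b}+\ip{E_k-d_{A_k}\chi_k+\psi_k\,d\varpi,D'}\\
-\ip{D_k+k^{-1}d_{A_k}\chi_k,[b,\chi_k]}+\varpi'\ip{D_k^n,b(\pa_\phi)}=o(1)\,\|(b,D')\|_{A_k}.
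\end{multline}
We have $\|u_k\|_2^2\le\Lambda$. Taking $b=0$ shows that $d_{A_k}\chi_k$ is bounded in $L^2$, so $\Pi_k\to0$ by \eqref{penalty}.

Relation \eqref{PS} is gauge covariant. By (U2), after changing gauge and passing to a subsequence, $A_k,\psi_k,\chi_k$ converge weakly in $W^{1,2}$ and strongly in $L^4$. Also $D_k\rightharpoonup D$ in $L^2$ and $N_k\to N$ uniformly on $X_j$. The limit solves \eqref{sys}.

Now take $(b,D')=(A_k-A,D_k-D)$. Then $\curl_{A_k}b=B_k-B+o(1)$ in $L^2$. By \eqref{penalty} and Gauss' law for the limit, $\int\ip{d_{A_k}\chi_k,D_k-D}\to0$. The terms containing $\psi_k$ or an undifferentiated $b$ tend to zero by strong convergence. Hence $\int(G_0+N_k)(u_k,u_k-u)\to0$, and so $u_k\to u$ in $L^2$. It follows that $S(\Phi_k)\to S(\Phi)$ in $L^1$. By (Cl), a weak-$*$ limit $N$ of the $N_k$ lies in $\pa\tW(S(\Phi))$. The bounds pass to the limit, and $|\cH_j(x_k)-\omega_k|\le\ep\Lambda+o(1)$ gives \eqref{window}.
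\end{proof}

\section{A priori estimates for critical points}\label{s5}

Throughout this section $G=G_0+N$, where $N\in\cN$ is arbitrary and $\ep$ is small. None of the constants depend on $K$ or $\alpha$. After a local estimate in \S\ref{s51}, we show in \S\ref{s52} that no energy collects near the ends of $X_j$. In \S\ref{s53} we deduce a bound on the source.

\subsection{Local regularity}\label{s51}

\begin{lemm}\label{local}
Consider a weak solution of \eqref{sys} on a unit ball or half-ball in $\RR^3$, with the boundary conditions imposed on the flat part. Suppose that $\sH$ is uniformly positive and Lipschitz. Let
\[
m=\|B\|_2+\|D\|_2+\|\chi\|_2+\|\psi\|_2,
\]
where the last term is omitted if $d\varpi=0$. Then near each point of the ball of half the radius there is a gauge in which $\|(A,\chi)\|_{W^{2,q}}\le C_qm$ for every $q<\infty$. In particular $|B|+|D|+|\chi|\le Cm$ there. The constants depend on the bounds for the coefficients and on an upper bound for $m$.
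\end{lemm}

\begin{proof}
By H\"older's inequality, (U1) applies on neighborhoods of a definite size. Solve the first equation of \eqref{sys} for $D$. The principal part of the next two equations then comes from the inverse Legendre transform $\sL$ of $\sH$, which is positive in $B$ and negative in $E$. Reverse the sign of the equation for $\chi$, and add $\int\ip{d^*A,d^*b}=0$. The principal bilinear form becomes
\[
\int\sL\big((\curl A,d\chi),(\curl b,-d\eta)\big)+\ip{d^*A,d^*b}.
\]
The mixed terms cancel on the diagonal. So by Gaffney's inequality, this form is coercive on pairs $(b,\eta)$ for which $\eta$ and the normal part of $b$ vanish on the boundary. The $L^q$ theory of \cite{ADN} therefore applies.

With $f=(A,\chi)$, the remaining terms are bounded by $C(1+|f|)(|\nabla f|+|f|^2+|\psi|)$, where $\psi$ occurs only if $d\varpi\ne0$. The equation $d_A\psi=-\iota_{\pa_\phi}F$ gives $\psi$ the same first-order regularity as $f$. We obtain successively $f\in W^{2,3/2}$, $W^{2,5/2}$, $W^{2,15}$, and then $W^{2,q}$ for all $q$. At each stage the bound is linear in $m$.
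\end{proof}

\subsection{The conservation law}\label{s52}

The next result plays the role of the no-neck argument in \cite[\S5.7]{CFL}.

\begin{prop}\label{tails}
A solution of \eqref{sys} on $X_j$ with $\|u\|_2^2\le\Lambda$ satisfies
\begin{equation}\label{decay}
\begin{aligned}
\int_{[-j,s]\times S^2}|u|^2&\le CP^{3/4},&\quad\|\chi(s,\cdot)\|_{L^2(S^2)}&\le CP^{7/8}&&\text{for }s\le-s_0,\\
\int_{[s,j]\times S^2}|u|^2&\le C/r,&\quad\|\chi(s,\cdot)\|_{L^2(S^2)}&\le C/r&&\text{for }s\ge s_0 .
\end{aligned}
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{local}, $\Phi$ is of class $W^{1,q}$ up to the boundary. For $|s|>s_0$ we have $\dv_AB=\dv_AD=0$, $\curl_AE=[B,\chi]$ and $\curl_AH=[\chi,D]$. In the following divergence the two commutator terms cancel:
\[
\dv\big(\ip{H_s,B}+\ip{E_s,D}\big)=\ip{\nabla^A_sH,B}+\ip{\nabla^A_sE,D}=\tfrac12\pa_s\big(\sH(\Phi,\Phi)\big)+\tfrac12(\pa_s\sH)(\Phi,\Phi).
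\]
Hence
\[
Q(s):=\int_{S^2}2\sH(\Phi,\Phi^n)-\sH(\Phi,\Phi)\qquad\text{satisfies}\qquad Q'=\int_{S^2}(\pa_s\sH)(\Phi,\Phi).
\]
On $\pa X_j$ we have $H^t=E^t=0$. So $Q(\pm j)=\int_{S^2}\sH(\Phi,\Phi)\ge0$.

At either end, let $e_n(s)$ and $e_t(s)$ be the integrals over $S^2$ of $G_\pm$ applied to the normal and tangential parts of $u$, and let $e=e_n+e_t$. Put $\delta=\ep+\sqrt P$ at the inner end and $\delta=r^{-3/4}$ at the outer end. By \eqref{ends} and \eqref{cN}, for $|s|$ larger than a constant,
\[
Q=e_n-e_t+O(\delta e),\qquad Q'=p\,e_n+O(|p|\delta e).
\]
Therefore
\[
\Big(\frac Q{\sqrt P}\Big)'=\frac{p\,e}{2\sqrt P}\,\big(1+O(\delta)\big).
\]

Let $J(s)$ be the integral of $|p|e/(2\sqrt P)$ between $s$ and the nearer endpoint $\pm j$. Recall that $p>0$ at the inner end and $p<0$ at the outer end. Since $Q(\pm j)\ge0$, we get $Q/\sqrt P\ge(1-C\delta)J$ in both cases. As $Q\le(1+C\delta)e$, this gives
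\[
(1-C\delta)\,J\le e/\sqrt P,\qquad\text{that is,}\qquad|J'|\ge\tfrac12(1-C\delta)|p|\,J .
\]
In a fixed unit interval there is a point where $e\le C\Lambda$, and there $J\le C$. We integrate from this point towards the end.

At the inner end we may assume $1-C\delta\ge\frac12$. Then $J\le CP^{1/4}$, and $\int_{-j}^se\le C\sqrt P\,J\le CP^{3/4}$. At the outer end $\delta|p|$ is integrable. So $J\le C\sqrt P$, and $\int_s^je\le CJ\le C/r$. The bounds on $\chi$ follow by integrating $|\nabla_s^A\chi|=|E_s|\le C\sqrt P|u|$ from $\pa X_j$.
\end{proof}

\subsection{Estimates at the horizon and at infinity}\label{s53}

\begin{prop}\label{horizon}
There is a constant $K$ with the following property. Consider a solution of \eqref{sys} on $X$ which satisfies $\|u\|_2^2\le\Lambda$, \eqref{poincare}, and \eqref{decay} with $j=\infty$. Then $|u|+|\chi|\le C/r$ on $\{r\ge2\}$. The connection $A$ and the form $\chi\,d\tau$ extend over the bolt with regularity $W^{1,10}$. Finally, $S(\Phi)\in\frac12\cK$.
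\end{prop}

\begin{proof}
On compact subsets of $X$ we use Lemma \ref{local} directly. On $\{r\sim R\}$ we replace $s,\chi,\sH$ by $s/R,R\chi,R\sH$, treating $D$ and $\sH$ as densities. By \eqref{decay} the lemma applies uniformly in $R$, and it gives $|u|+|\chi|\le C/r$. Hence $|S(\Phi)|\le Cr^{-4}$.

Near the horizon put $\rho=\sqrt P$, which is comparable to the $\hat g$-distance from the bolt. Put
\[
b=\chi\,d\tau,\qquad\Psi=|u|/\rho+|\chi|/\rho^2 .
\]
On $(M,\hat g)$ we have $|F|+|\nabla^Ab|+|b|/\rho\le C\Psi$ and $|S(\Phi)|\le C(|F|^2+|d_Ab|^2)$. So it suffices to bound $A$ and $b$ in $W^{1,10}$ near the bolt.

\emph{Step 1.} Consider the product of a unit interval in $s$ with a disc of radius $\rho$ in $S^2$, and dilate the disc to unit size. By \eqref{cN} the coefficients are then uniformly Lipschitz. Lemma \ref{local} and \eqref{decay} give, at the center of this box,
\[
\rho^4\Psi^2\le C\int_{\rm box}\big(|u|^2+\rho^{-2}|\chi|^2\big)\le C\rho^{3/2}.
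\]
Thus $\Psi\le C\rho^{-5/4}$. Integrating the first inequality over the centers gives $\int_{S^2}\Psi^2\le C\rho^{-1/2}$. Therefore $\int_{S^2}\Psi^3\le C\rho^{-7/4}$, and $\Psi$ is bounded in $L^3$ near the bolt.

\emph{Step 2.} Let $f_i(s)$ equal $s$ for $s\ge-i$ and be constant for $s\le-i-1$, with $0\le f_i'\le1$. The pullbacks of $A$ by $f_i\times\mathrm{id}_{S^2}$ extend over the bolt. By Step 1 their curvatures are bounded in $L^3$. By (U2) they subconverge modulo gauge to a $W^{1,3}$ connection, which is gauge equivalent to $A$ off the bolt. By (U1), on balls of a fixed small radius we may assume that $d^*A=0$ and $\|A\|_{W^{1,3}}\le C$. Since $\nabla^Ab$ and $b/\rho$ lie in $L^3$, we also have $\|b\|_{W^{1,3}}\le C$. Moreover $d_A^*b=0$, because $\chi$ is parallel along $\pa_\tau$.

\emph{Step 3.} Use $\hat g$ to regard $H$ and $D$ as $2$-forms $\Xi_1$ and $\Xi_2$ on $M$. By \eqref{ends} and \eqref{cN},
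\[
(\Xi_1,\Xi_2)=\big(1+O(\ep+\rho)\big)(F,d_Ab),
\]
and \eqref{sys} reads $d_A^*\Xi_1=O(|b||\Xi_2|)$ and $d_A^*\Xi_2=0$. These equations hold weakly across the bolt, since cutting off at distance $\rho_0$ produces an error $O(\|\Psi\|_{L^2(\{\rho<2\rho_0\})})$. So $f=(A,b)$ solves a divergence-form system
\[
\Delta_{\hat g}f=\dv\big(O(\ep+\rho)\nabla f+O(|f|^2)\big)+O\big(|f||\nabla f|+|f|^3\big).
\]
For small $\ep$ and small balls, the Calder\'on--Zygmund estimates hold for this system in $W^{1,q}$ for $3\le q\le10$. Since $f\in W^{1,3}\subset L^{12}$, the nonlinear terms lie in $W^{-1,6}$. Hence $f\in W^{1,6}\subset L^\infty$. A second application gives $f\in W^{1,10}$, with a uniform bound.
\end{proof}

\section{Proof of the main theorem}\label{s6}

Fix $\ep$ small, then $K$ as in Proposition \ref{horizon}, and then $\alpha_0$ as in Proposition \ref{W}. In \S\ref{s61} we let $j\to\infty$ and verify the field equations. In \S\ref{s62} we show that the limit is non-abelian.

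\subsection{Passing to the limit}\label{s61}

\begin{proof}[Proof of Theorem \ref{main} {\rm(a)} and {\rm(b)}]
Consider the solutions on $X_j$ given by Proposition \ref{minmax}. By \eqref{poincare}, \eqref{decay} and Lemma \ref{local}, they are locally bounded in $W^{2,q}$ in local gauges. By the usual patching argument \cite{Weh}, a subsequence converges modulo gauge in $C^1_{\rm loc}(X)$, and $N_j\to N$ locally uniformly. The limit solves \eqref{sys} on $X$ and satisfies the hypotheses of Proposition \ref{horizon}.

By \eqref{decay} no energy is lost. So $S(\Phi_j)\to S(\Phi)$ in $L^1$, and
\begin{equation}\label{final}
L_e+c_1\le\cH(A,D)\le L_m-c_1 .
\end{equation}
By (Cl) we have $N\in\pa\tW(S(\Phi))$. Proposition \ref{horizon} gives $S(\Phi)\in\frac12\cK$. Lemma \ref{extension} therefore yields
\[
G_0+N=G_g,\qquad\text{where }g=g(S(\Phi))=g_0+h .
\]
Thus the connection \eqref{bA} is Yang--Mills for $g$. By \eqref{legendre}, the derivative of $\sH_g$ in $g$ at fixed $(B,D)$ equals that of $\sL_g$ at fixed $(B,E)$. So $(G_g'k,S(\Phi))=-\frac12\int\ip{\bT,k}_g\vol_g$, and \eqref{gf} becomes
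\begin{equation}\label{deturck}
(\Ein_g-\alpha\bT)^{\sharp_g}\vol_g+(\beta^*\beta h)^{\sharp_{g_0}}\vol_{g_0}=0 .
\end{equation}

We next prove smoothness. Near the horizon $Z$ is a Killing field, and in a $Z$-invariant gauge we have $\bA=A+\chi\,dt$ in the coordinates $(t,s,\theta,\tilde\phi)$. On $M$ this is the complex connection $A-ib$, which is of class $W^{1,10}$. It solves the Yang--Mills equation for $g$, also across the bolt, by the cutoff argument used above. Near the bolt $g/\Sigma$ is close to $\hat g$, so this equation is elliptic when combined with $d^*A=0$ and $d_A^*b=0$. Away from the bolt we have the elliptic system of Lemma \ref{local}. Equation \eqref{deturck} is elliptic on invariant tensors, as in Step 1 of Proposition \ref{nondeg}. Starting from $g\in C^{1,1/5}$ and applying Schauder estimates to the two equations in turn, we find that $g$, $A$ and $b$ are smooth on $M$.

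Since $\iota_{\pa_\tau}F=0$, in the radial gauge from the bolt both $A$ and $b$ are invariant under rotations of $w$. So (a) follows from \S\ref{s21}. Propositions \ref{W} and \ref{horizon} give (b), the bound on $\pa^2h$ coming from Schauder estimates for \eqref{deturck} on rescaled annuli.

It remains to remove the gauge-fixing term. The tensors $\Ein_g$ and $\bT$ are divergence-free. Taking the divergence of \eqref{deturck}, we see that $\beta h$ is annihilated by an operator $W^{2,5}_{-3/4}\to L^5_{-11/4}$ which differs from $\delta\beta^*=\frac12\nabla^*\nabla$ by $O(\alpha)$ in norm. Interior estimates for this operator show that $\beta h\in W^{2,5}_{-3/4}$. After decreasing $\alpha_0$, Proposition \ref{nondeg} gives $\beta h=0$. Hence \eqref{EYM} holds.
\end{proof}

\subsection{Irreducibility}\label{s62}

\begin{proof}[Proof of Theorem \ref{main} {\rm(c)}]
Put $A_t=\chi-\varpi\psi$. By \eqref{sys}, $d_{\bA}\psi=-\iota_{\pa_\phi}\bF$ and $d_{\bA}A_t=-\iota_{\pa_t}\bF$. By \eqref{poincare}, $|\psi|=n$ on the axis. So only irreducibility needs proof.

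First, $\bA$ is not flat. Otherwise $|A_t|$ and $|\psi|$ would be constant, whereas $|A_t|$ tends to $0$ at infinity and to $n\Omega$ at the horizon.

Suppose that $v$ is a parallel unit section. Then $\bF$ is a multiple of $v$. The components of $\psi$ and $A_t$ orthogonal to $v$ are parallel, so they vanish because $\bF\not\equiv0$. Thus $(\Phi,\chi,\psi)$ is $v$ times a real-valued solution of \eqref{sys}, with $\psi=\pm n$ on each half of the axis. Replacing $v$ by $-v$ if necessary, we find $*\in\{e,m\}$ such that $\psi'=\psi-\psi_*$ vanishes on the axis.

Put $\Phi'=\Phi-\Phi_*$. The flux of $B'$ through $S^2$ is zero. So $B'=\curl A'$ for an axisymmetric form $A'$ with no $ds$-component. We have $A'(\pa_\phi)=\psi'$. Since $|u|+|u_*|\le C\sqrt P$, we also have $|A'|\le C\log(2r)$.

Let $\mathcal B$ be the symmetric bilinear form obtained by polarizing $\cH$ in $(\Phi,\psi)$. Test the equations for $\Phi$ and for $\Phi_*$ against $(A',D')$. The boundary terms are $O(\sqrt P\log(2r))$, so they vanish at both ends. We obtain
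\[
\mathcal B(\Phi_*,\Phi')=0,\qquad\mathcal B(\Phi,\Phi')=-\int N(u,u').
\]
Therefore $|\cH(A,D)-L_*|=|\mathcal B(\Phi+\Phi_*,\Phi')|\le C\ep$, where $C$ depends only on $a$ and $n$. For small $\ep$ this contradicts \eqref{final}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} {\rm(d)}]
Suppose that $\alpha>0$ and that $g$ is a Kerr--Newman metric. Then $\bT$ is the stress tensor of a Maxwell field $f$. Since $\bT\not\equiv0$, the charge is non-zero, and so the self-dual part $f^+$ satisfies $f^+\wedge f^+\ne0$ everywhere.

Identify trace-free symmetric tensors with Hermitian elements of $\Lambda^+\otimes\overline{\Lambda^+}$. The equality of stress tensors then reads
\[
\sum_{i=1}^3\bF_i^+\otimes\overline{\bF_i^+}=f^+\otimes\overline{f^+}.
\]
Hence $\bF^+=v\,f^+$, where $v$ is a unit section of the complexified adjoint bundle. From $d_{\bA}\bF^+=0$ and $df^+=0$ we get $d_{\bA}v\wedge f^+=0$, and therefore $d_{\bA}v=0$. The real or the imaginary part of $v$ contradicts (c).
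\end{proof}

\appendix
\section{Standard facts}\label{app}

\noindent\textbf{(U1)} \cite{U}, \cite[Theorem B]{Weh}. Consider a Riemannian $d$-manifold, possibly with boundary, and let $p>d/2$. Every point has arbitrarily small neighborhoods with the following property. Each $W^{1,p}$ connection with $\|F\|_{d/2}$ sufficiently small has a gauge in which $d^*A=0$, the normal component of $A$ vanishes on the boundary, and $\|A\|_{W^{1,p}}\le C\|F\|_p$.

\medskip\noindent\textbf{(U2)} \cite{U}, \cite[Theorem A]{Weh}. On a compact $d$-manifold, possibly with boundary, let a sequence of $W^{1,p}$ connections have curvatures bounded in $L^p$, where $p>d/2$. Then a subsequence converges weakly in $W^{1,p}$ after $W^{2,p}$ gauge transformations.

\medskip\noindent\textbf{(Cl)} \cite[Propositions 2.1.2 and 2.1.5, Theorem 2.3.10]{Cl}. Let $f$ be locally Lipschitz on a Banach space. Then $\pa f(x)$ is the set of functionals $\xi$ such that $\xi(v)\le\limsup_{y\to x,\,t\downarrow0}t^{-1}(f(y+tv)-f(y))$ for all $v$. It is non-empty, convex and weak-$*$ compact. If $x_i\to x$ and $\xi_i\in\pa f(x_i)$ converge weak-$*$ to $\xi$, then $\xi\in\pa f(x)$. If $\varphi$ is a $C^1$ map, then $\pa(f\circ\varphi)(x)\subset\pa f(\varphi(x))\circ d\varphi_x$.

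\medskip\noindent\textbf{(W)} \cite{LM}, \cite[\S1]{Ba}. Consider a second-order elliptic system with one end, on which it is asymptotic at a polynomial rate to the Laplacian of $\RR^3$. For $0<\delta<1$ and $1<p<\infty$, it is Fredholm from $W^{2,p}_{-\delta}$ to $L^p_{-\delta-2}$. Its space of solutions in $L^p_{-\delta}$ does not depend on $\delta$ or $p$. Away from the end the proof uses only local elliptic estimates, so it applies to the spaces of \S\ref{s21}.

\medskip\noindent\textbf{(V)} \cite{Ca,We}. An invariant metric has the form $-\varrho^2\sx^{-1}dt^2+\sx(d\phi-\sw\,dt)^2+q$, where $q$ is a metric on the orbit space. The vacuum equations have the following consequences.
\begin{itemize}
\item The function $\varrho$ is $q$-harmonic. We denote its conjugate by $z$.
\item With $\eta=g(\pa_\phi,\cdot)$, the twist form $*(\eta\wedge d\eta)$ is exact. We write it as $d\sy$.
\item The pair $(\sx,\sy)$ is a harmonic map from $\{\varrho>0\}$, with the metric $d\varrho^2+dz^2+\varrho^2d\phi^2$, to the hyperbolic plane with the metric $(d\sx^2+d\sy^2)/\sx^2$.
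\item If $q=e^{2\lambda}(d\varrho^2+dz^2)$, then $d\sw$ and $d\lambda$ are explicit expressions in $\varrho$, $\sx$ and the first derivatives of $\sx$ and $\sy$ in $(\varrho,z)$.
\end{itemize}
These statements come from identities for the Ricci tensor, so their linearizations hold for solutions of $\Ric'(h)=0$.

\end{document}
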